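# The computational breakdown point of linear regression with corrupted responses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $k$-sparse linear regression in $\mathbb R^d$ with a Gaussian design, when an adversary changes a fraction $\varepsilon$ of the responses. $\ell_1$ regression tolerates $\varepsilon<0.239\ldots$, and Karmalkar and Price asked whether any polynomial-time algorithm can reach $1/2$. We show that $0.239\ldots$ is the first of a sequence of thresholds $\varepsilon_1<\varepsilon_2\le\varepsilon_3\le\cdots$. For $\varepsilon_{m-1}<\varepsilon<\varepsilon_m$, efficient estimation takes $k+\min(k,\sqrt d)^m$ samples, up to logarithmic factors. The upper bounds are polynomial-time algorithms. The matching lower bounds hold for statistical queries and low-degree polynomials. In particular, $O(d)$ samples suffice to correct $31\%$ of the responses, while $32\%$ is hard. For sparse regression with nearly linear sample size, we also determine the exact smallest maximum bias of an efficient estimator and show that a convex M-estimator attains it.

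## 1. Introduction

Let $X\in\mathbb R^{n\times d}$, $d\ge2$, have independent rows $x_i\sim N(0,I_d)$. We observe $X$ and
$$y=X\beta+\text{noise}+\text{outliers},\qquad \|\beta\|_0\le k .$$
The outlier vector has at most $\varepsilon n$ nonzero entries. An adversary who sees all the data chooses their positions and values.

Katayama and Fujisawa [KF], following She and Owen [SO], study regression with such a sparse outlier vector. They observe that the most robust losses are nonconvex, and that guarantees must therefore concern what an algorithm actually outputs. This raises the general question of how robust a computable estimator can be. We answer it for the two classical measures of robustness, the breakdown point and the maximum bias.

### Previous results

*Breakdown point.* Exhaustive search tolerates every $\varepsilon<1/2$ with $n=O(k\log(ed/k))$. Candès and Tao [CT] showed that $\ell_1$ regression tolerates a constant $\varepsilon$. Dwork, McSherry and Talwar [DMT] found its exact threshold $0.239\ldots$, attained with $n=O(d)$. Karmalkar and Price [KP] obtained the same threshold with $n=O(k\log(ed/k))$. They left open "whether any polynomial time algorithm can be robust for all $\eta<0.5$". To my knowledge, $0.239\ldots$ has remained the best guarantee at these sample sizes.

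*Larger samples.* Sum-of-squares algorithms [KKK, RY] solve list-decodable regression with inlier fraction $\alpha$ using $d^{O(1/\alpha^4)}$ samples, and [DKPPS] proves a $d^{\Omega(1/\sqrt\alpha)}$ statistical query lower bound. Their model differs from ours: the inliers are an i.i.d. sample and the outliers may have arbitrary covariates.

*Bias.* For small $\varepsilon$ and unit noise, convex estimators have error $\sqrt{k\log d/n}+\varepsilon$ up to logarithmic factors [DT, SF, T]. The intractable regression depth estimator removes these factors [G]. When the outlier positions are independent of $X$, [DGKPX] proves a computational barrier at error of order $\varepsilon$.

### New results

Write $Z\sim N(0,1)$, with law $\gamma$, density $\varphi$ and distribution function $\Phi$. Let $h_j$ be the orthonormal Hermite polynomials. Call a pair of real random variables $(Z,Y)$ **$m$-hidden** if
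$$\mathbb E[h_j(Z)\mid Y]=0\qquad(1\le j\le m).$$
Define
$$\alpha_m=\sup\{\mathbb P(Y=Z):(Z,Y)\text{ is $m$-hidden}\},\qquad \varepsilon_m=1-\alpha_m,\qquad K=\min(k,\sqrt d).$$
Call $\beta$ **$(\alpha,\sigma)$-consistent** with $y$ if it is $k$-sparse and $|y_i-\langle x_i,\beta\rangle|\le\sigma$ for at least $\alpha n$ indices.

**Theorem 1 (algorithm).** *Fix $m\ge1$, $\alpha\in(\alpha_m,1]$ and $\eta\in(0,1)$. There are a constant $C$ and an algorithm with the following property. Suppose that either*

* *(a) $n\ge C(k\log d)^m$, or*
* *(b) $n\ge Cd$ if $m\le2$, and $n\ge Cd^{m/2}\log^C(2d)$ if $m\ge3$.*

*Then, with probability at least $1-\eta$ over $X$, the following holds for all $y\in\mathbb R^n$ and $\sigma>0$. Given $(X,y,k,\sigma)$, the algorithm outputs at most $\lfloor1/\alpha\rfloor$ vectors, and every $(\alpha,\sigma)$-consistent $\beta$ is within distance $C\sigma$ of one of them. It uses $\mathrm{poly}(n,d^m)\log(2+\|y\|_\infty/\sigma)$ arithmetic operations.*

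For $\alpha>1/2$ the output is a single estimate. Gaussian noise is covered by decreasing $\alpha$ slightly and multiplying $\sigma$ by a constant. Without noise, $\sigma$ can be any target accuracy.

We next describe the lower bounds. Given a pair $(Z,Y)$ and a unit vector $v$, let $P_v$ be the law of $(x,y)$, where $x\sim N(0,I_d)$ and $y$ is drawn from the law of $Y$ given $Z=\langle x,v\rangle$. Let $Q$ be the product of the marginals of $x$ and $y$. Draw $v$ uniformly among vectors with $\lfloor K\rfloor$ nonzero entries, each equal to $\pm\lfloor K\rfloor^{-1/2}$.

A $\mathrm{VSTAT}(n)$ oracle [FGRVX] answers a $[0,1]$-valued query with mean $p$ to accuracy $\max(1/n,\sqrt{p(1-p)/n})$. It models access to $n$ samples.

Say that the pair is **hard below $K^{m+1}$** if the following two statements hold whenever $D\ge m+1$ is an integer and $Dn^{1/(m+1)}=o(K)$.

* **(LD)** Let $f\in L^2(Q^n)$ be a polynomial of degree at most $D$ in $X$, with coefficients that are arbitrary functions of $y$. Then, uniformly in $f$,
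$$|\mathbb E_v\mathbb E_{P_v^n}f-\mathbb E_{Q^n}f|\le o(1)\sqrt{\operatorname{Var}_{Q^n}f}.$$
* **(SQ)** There is a $\mathrm{VSTAT}(n)$ oracle for $P_v$ with the following property. If an algorithm makes $o(e^D)$ queries and outputs a list of bounded size, then with probability $1-o(1)$ every $b$ in the list satisfies $|\langle b,v\rangle|\le d^{-1/4}\|b\|$.

Taking $D\approx\log^2d$ gives the usual superpolynomial lower bounds for $n\le K^{m+1}/\mathrm{polylog}\,d$. Statement (LD) concerns testing. An estimate correlated with $v$ yields a test, by checking it on fresh samples.

**Theorem 2 (lower bound).** *Fix $m\ge1$, $\alpha<\alpha_m$ and $\sigma>0$. There is a pair that is hard below $K^{m+1}$ and for which $P_v$ has the form*
$$y=\langle x,v\rangle+\text{noise}+\text{outlier},\qquad \mathbb P(\text{outlier}=0)>\alpha .$$
*The noise is independent of the other terms. It may be taken uniform on $[-\sigma,\sigma]$ or $N(0,\sigma^2)$.*

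In particular, the error in (SQ) is at least $1-o(1)$, however small $\sigma$ is.

**Theorem 3 (the thresholds).**

1. $\varepsilon_1=\mathbb P(|Z|>\sqrt{2\ln2})=0.239\ldots$
2. $0.311<\varepsilon_2\le\mathbb P(|Z|>1)=0.317\ldots$
3. $\varepsilon_{12}>1/2$, *and* $\alpha_m\sim\sqrt{\pi/m}$ *as* $m\to\infty$.

Up to logarithmic factors, the efficient sample complexity is therefore as follows.

| Outlier fraction | $k\le\sqrt d$ | $k=d$ |
|---|---|---|
| $\varepsilon<\varepsilon_1\approx0.239$ (known) | $k$ | $d$ |
| $\varepsilon_1<\varepsilon<\varepsilon_2\approx0.31$ | $k^2$ | $d$ |
| $\varepsilon_{m-1}<\varepsilon<\varepsilon_m$, $m\ge3$ | $k^m$ | $d^{m/2}$ |

This answers the question of [KP]. Polynomial time reaches every $\varepsilon<1/2$ with $\tilde O(K^{12})$ samples. With nearly linear sample size, the limit is $\varepsilon_1$ for $k=d^c$, $0<c<1$, and it is $\varepsilon_2$ for $k=d$. For list decoding with a small inlier fraction $\alpha$, the sample complexity is $K^{(\pi+o(1))/\alpha^2}$.

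Our last result identifies the exact error below the first threshold.

**Theorem 4 (maximum bias).** *Let the noise be $N(0,I_n)$ and fix $0<\varepsilon<\varepsilon_1$. The number $B(\varepsilon)\in(0,\infty)$ defined in (7) has the following properties.*

1. *For every $b>B(\varepsilon)$ there are a convex Lipschitz loss $\Psi$ and a constant $c>0$ such that, if $k\log d=o(n)$, then with probability $1-o(1)$ and for every adversary, every minimizer of*
$$\beta'\mapsto\frac1n\sum_i\Psi(y_i-\langle x_i,\beta'\rangle)+\frac c{\sqrt k}\|\beta'\|_1$$
*is within distance $b$ of $\beta$.*
2. *For every $0<b<B(\varepsilon)$ there is an instance with $\beta=bv$ and corruption probability less than $\varepsilon$ that is hard below $K^2$. The error in (SQ) is then at least $b-o(1)$.*
3. *$B(\varepsilon)\asymp\varepsilon\sqrt{\log(1/\varepsilon)}$ as $\varepsilon\to0$.*

Thus, for $k\log d\ll n\le K^2/\mathrm{polylog}\,d$, efficient nonconvex methods cannot improve the worst-case bias of convex ones. Regression depth has bias $O(\varepsilon)$; the argument of [G] covers our adversary because changing $\varepsilon n$ points changes the depth by at most $\varepsilon$. The factor $\sqrt{\log(1/\varepsilon)}$ is therefore a cost of efficient computation.

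**Scope.** All hardness statements mean (LD) and (SQ). These are unconditional results about restricted models. They are the standard evidence of hardness in this area, though such predictions can fail [JV], and I do not give a reduction from a standard hard problem. The constants in Theorem 1 come from a compactness argument, and I make no claim of practicality.

**Borrowed ideas.** An $m$-hidden pair is one whose *generative exponent* exceeds $m$, in the sense of [DPLB]; see [CWLYW] for the sparse version. Proposition 8 is the moment-matching argument of these papers and [DKS], included for completeness. Extracting a few directions from Hermite tensors of transformed labels is familiar from agnostic learning, for example [DIKR]. The relaxation for odd tensors uses the Cauchy–Schwarz device of [BM]. The periodic construction in Section 4 is inspired by [BRST].

## 2. The algorithm

The residuals of any inaccurate estimate must correlate with a Hermite polynomial of degree at most $m$ in the direction of the error (Lemma 5). An adaptive adversary can create spurious correlations, but only in boundedly many directions (Lemma 7). We try all these directions, repeat a bounded number of times, and prune.

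Put $p=\max(2,m)$, let $W_p$ be the Wasserstein distance, and let $\psi_l(y)=(y/(1+|y|))^l$ for $l\ge0$.

**Lemma 5.** *Let $\alpha>\alpha_m$ and $a\in(0,1)$. The following holds for every sufficiently large integer $L$. Suppose $r\in[a,1]$ and the random variables $U,Y$ satisfy*
$$W_p(\operatorname{law}U,\gamma)\le1/L,\qquad \mathbb P(|Y-rU|\le1/L)\ge\alpha .$$
*Then $|\mathbb E\,h_j(U)\psi_l(Y)|\ge1/L$ for some $1\le j\le m$ and $0\le l\le L$.*

*Proof.* Otherwise take counterexamples $(U_L,Y_L,r_L)$ with $L\to\infty$. Along a subsequence, $r_L\to r$ and $(U_L,Y_L)$ converges in law on $\mathbb R\times[-\infty,\infty]$ to some $(Z,Y)$ with $Z\sim\gamma$. The portmanteau theorem gives $\mathbb P(Y=rZ)\ge\alpha$.

Convergence in $W_p$ makes $|U_L|^p$ uniformly integrable. Hence $\mathbb E\,h_j(Z)\psi_l(Y)=0$ for all $l\ge0$ and $1\le j\le m$. The $\psi_l$ span a dense subspace of $C[-\infty,\infty]$, so $\mathbb E[h_j(Z)\mid Y]=0$.

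Let $Y'=Y/r$ when $Y$ is finite, and $Y'=0$ otherwise. Then $(Z,Y')$ is $m$-hidden and $\mathbb P(Y'=Z)\ge\alpha>\alpha_m$, a contradiction. ∎

**Lemma 6.** *Let $\delta>0$ and $n\ge C(s\log(ed/s))^{p/2}$, with $C=C(m,\delta,\eta)$. With probability at least $1-\eta/2$, for every $s$-sparse unit vector $v$, the empirical law of the entries of $Xv$ is within $\delta$ of $\gamma$ in $W_p$.*

*Proof.* For $z\in\mathbb R^n$, let $F(z)$ be the $W_p$ distance from its empirical law to $\gamma$. Then
$$|F(z)-F(z')|\le n^{-1/p}\|z-z'\|_p\le n^{-1/p}\|z-z'\|_2 .$$
Fix a small $\theta>0$. For large $n$ we have $\mathbb EF(Xv)\le\theta$, and Gaussian concentration gives $\mathbb P(F(Xv)>2\theta)\le\exp(-\theta^2n^{2/p}/2)$.

Take a $\theta$-net of the unit sphere of each $s$-dimensional coordinate subspace. The nets have at most $(3ed/(\theta s))^s$ points in total. With probability at least $1-\eta/2$, therefore, $F(Xv)\le2\theta$ at all of them. Let $S$ be the supremum of $F(Xv)$ over $s$-sparse unit vectors. Approximating within the same coordinate subspace gives $S\le2\theta+\theta(S+\|Z\|_{L^p})$. For small $\theta$ this implies $S\le\delta$. ∎

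**Lemma 7.** *Fix $\tau>0$. Assume condition (a) with $s$ in place of $k$, or condition (b), with $C=C(m,\tau,\eta)$. With probability at least $1-\eta/2$, the following holds for all $1\le j\le m$ and all $w\in[-1,1]^n$. In polynomial time one can compute at most $16/\tau^2$ unit vectors such that, for every $s$-sparse unit vector $v$ with*
$$\Big|\frac1n\sum_iw_ih_j(\langle x_i,v\rangle)\Big|\ge\tau,$$
*one of the computed vectors $u$ satisfies $\langle u,v\rangle\ge\tau/3$.*

*Proof.* Let $H_j(x)$ be the symmetric Hermite tensor, defined by $\langle H_j(x),v^{\otimes j}\rangle=h_j(\langle x,v\rangle)$ for unit $v$. It satisfies $\mathbb E\langle H_j(x),A\rangle^2\le\|A\|_F^2$ for every tensor $A$.

We will construct a compact convex set $\mathcal C=-\mathcal C$ of order-$j$ tensors. It lies in the Frobenius unit ball, contains $v^{\otimes j}$ for all $s$-sparse unit $v$, and has a semidefinite description of polynomial size. With probability at least $1-\eta/(2m)$ it will satisfy
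$$\frac1n\sum_i|\langle H_j(x_i),A\rangle|\le\|A\|_F+\tau/4\qquad\text{for all }A\in\mathcal C.\tag{1}$$
Write $\|T\|_{\mathcal C}=\max_{A\in\mathcal C}\langle T,A\rangle$.

**Step 1: (1) implies the lemma.** Let $T=n^{-1}\sum_iw_iH_j(x_i)$. By the minimax theorem and (1),
$$\min_{\|T'\|_F\le1}\|T-T'\|_{\mathcal C}=\max_{A\in\mathcal C}\big(\langle T,A\rangle-\|A\|_F\big)\le\tau/4 .$$
By convex programming, find $T'$ with $\|T'\|_F\le1$ and $\|T-T'\|_{\mathcal C}\le\tau/2$. View $T'$ as a $d\times d^{j-1}$ matrix, with singular values $\lambda_i$ and left singular vectors $u_i$. Output $\pm u_i$ for each $i$ with $\lambda_i^2\ge\tau^2/8$. There are at most $8/\tau^2$ such indices.

For $v$ as in the statement, $|\langle T',v^{\otimes j}\rangle|\ge\tau/2$. Hence $\sum_i\lambda_i^2\langle u_i,v\rangle^2\ge\tau^2/4$. The discarded indices contribute at most $\tau^2/8$, and $\sum_i\lambda_i^2\le1$. So some retained index has $\langle u_i,v\rangle^2\ge\tau^2/8>(\tau/3)^2$.

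**Step 2: decoupling.** Let $x^{(1)},\dots,x^{(j)}$ be independent standard Gaussian vectors and let $x=j^{-1/2}\sum_tx^{(t)}$. Gaussian integration by parts against polynomials in $x$ gives
$$\mathbb E[x^{(1)}\otimes\cdots\otimes x^{(j)}\mid x]=\sqrt{j!}\,j^{-j/2}H_j(x).$$
Put $G=\sum_{i\le n}x_i^{(1)}\otimes\cdots\otimes x_i^{(j)}$, with all factors independent, and let $e_i$ be random signs. Symmetrization, the contraction principle [LT] and Jensen's inequality give
$$\mathbb E\sup_{A\in\mathcal C}\Big|\frac1n\sum_i|\langle H_j(x_i),A\rangle|-\mathbb E|\langle H_j(x),A\rangle|\Big|
\le\frac4n\mathbb E\Big\|\sum_ie_iH_j(x_i)\Big\|_{\mathcal C}\le\frac{C_j}n\mathbb E\|G\|_{\mathcal C}.$$
By Markov's inequality, (1) follows once $\mathbb E\|G\|_{\mathcal C}/n$ is a sufficiently small constant.

**Step 3: case (a).** Take $\mathcal C=\{A:\|A\|_F\le1,\ \|A\|_1\le s^{j/2}\}$, with the entrywise $\ell_1$ norm. Each entry of $G$ is a degree-$j$ Gaussian polynomial with second moment $n$. By hypercontractivity, its $L^q$ norm is at most $q^{j/2}\sqrt n$. Taking $q=2+j\log d$ gives $\mathbb E\|G\|_{\mathcal C}\le C_j\sqrt n\,(s\log d)^{j/2}$, which suffices.

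**Step 4: case (b), $j\le2$.** For $j=1$ take the Euclidean unit ball, so that $\mathbb E\|G\|_{\mathcal C}\le\sqrt{nd}$. For $j=2$ take the nuclear norm unit ball. Then $G=X_1^\top X_2$ for independent Gaussian matrices. Conditioning on $X_1$ gives $\mathbb E\|G\|_{\rm op}\le2\sqrt d(\sqrt n+\sqrt d)$. In both cases $n\ge Cd$ suffices.

**Step 5: case (b), $j\ge3$.** In this step, $\lesssim$ hides constants and powers of $\log(nd)$, and matrix norms are operator norms. A bound on a random variable is meant in every fixed $L^r$ norm. We use two standard inequalities, in dimensions polynomial in $d$.

* Matrix Khintchine [Tr]: for fixed matrices $M_i$ and independent signs or standard Gaussians $g_i$,
$$\textstyle\|\sum g_iM_i\|^2\lesssim\|\sum M_iM_i^\top\|+\|\sum M_i^\top M_i\|.$$
* Rudelson's inequality [R]: for i.i.d. isotropic vectors with $\max_{i\le n}\|u_i\|^2\lesssim R$,
$$\textstyle\|\sum_{i\le n}u_iu_i^\top\|\lesssim n+R.$$

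Let $q=\lfloor j/2\rfloor$ and $N=d^q$. Let $b_i,c_i\in\mathbb R^N$ be independent $q$-fold tensor products of independent standard Gaussian vectors. They are isotropic, and $\max_i(\|b_i\|^2+\|c_i\|^2)\lesssim N$. Put $\Sigma=\sum_i(b_i\otimes c_i)(b_i\otimes c_i)^\top$. The two inequalities and Hölder's inequality give
$$\Big\|\sum_ig_ib_ic_i^\top\Big\|^2\lesssim N(n+N),\qquad\|\Sigma\|\lesssim n+N^2.\tag{2}$$

If $j$ is even, take for $\mathcal C$ the nuclear norm unit ball of $N\times N$ matrices. By (2) with signs $g_i$, we have $\mathbb E\|G\|_{\mathcal C}^2\lesssim nd^{j/2}+d^j$.

If $j$ is odd, view tensors as $d\times N^2$ matrices. For an $N^2\times N^2$ matrix $S$, define its rearrangement by $S^\sharp_{(I,I'),(J,J')}=S_{(I,J),(I',J')}$. Let $\mathcal C$ consist of all $A$ for which there exist $P,S$ with
$$\begin{pmatrix}P&A\\A^\top&S\end{pmatrix}\succeq0,\qquad \operatorname{tr}P\le1,\qquad\operatorname{tr}S\le1,\qquad\|S^\sharp\|_{\rm nuc}\le1 .$$
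The $2\times2$ minors show that $\|A\|_F\le1$. The choice $P=vv^\top$, $S=v^{\otimes2q}(v^{\otimes2q})^\top$ shows that $v^{\otimes j}\in\mathcal C$.

The slices of $G$ are $G_t=\sum_ig_{it}b_ic_i^\top$ for $t\le d$. Let $\mathbb E'$ denote expectation given all $b_i,c_i$. Conditionally, the slices are i.i.d., and their vectorizations have covariance $\Sigma$. Represent the block matrix above as the second moment of a random vector and apply Cauchy–Schwarz. This gives
$$\langle G,A\rangle^2\le\sum_t\operatorname{vec}(G_t)^\top S\operatorname{vec}(G_t)
=d\langle\Sigma,S\rangle+\Big\langle\sum_t\big(G_t\otimes G_t-\mathbb E'[G_t\otimes G_t]\big),S^\sharp\Big\rangle .$$
The first term is at most $d\|\Sigma\|$. The second is at most the operator norm of the centred sum. By conditional symmetrization, matrix Khintchine and (2), the expectation of that norm is
$$\lesssim\big(d\,\mathbb E\|G_1\|^4\big)^{1/2}\lesssim\sqrt d\,N(n+N).$$
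So again $\mathbb E\|G\|_{\mathcal C}^2\lesssim nd^{j/2}+d^j$. Condition (b) makes this a small multiple of $n^2$. ∎

### Proof of Theorem 1

In case (b), set $k=d$.

**Constants.** Let $\ell=\lfloor1/\alpha\rfloor$. Choose $\xi>0$ such that
$$(\ell+1)(\alpha-\xi)-\tbinom{\ell+1}2\xi>1.\tag{3}$$
Put $t=\xi/4$, $\theta=t/8$ and $a=\theta\sqrt\xi/8$. Take $L\ge2/\theta$ from Lemma 5. Define
$$h=\frac a{6L},\qquad J=\lceil h^{-2}\rceil,\qquad s_i=2k(1+36L^2)^i,\qquad s=\min(d,s_J).$$
Then $s=O(k)$. We work on the events of Lemma 6, with $\delta=\min(1/L,t\sqrt{\xi/2})$, and Lemma 7, with $\tau=1/L$. Both events depend only on $X$.

For every nonzero $s$-sparse $u$, Lemma 6 gives
$$\frac1n\sum_i\langle x_i,u\rangle^2\le4\|u\|^2,\qquad
\frac1n\#\{i:|\langle x_i,u\rangle|\le t\|u\|\}\le\mathbb P(|Z|\le2t)+\frac{\delta^2}{t^2}\le\xi.\tag{4}$$

**Invariant.** We maintain a radius $\rho$ and a list of at most $\ell$ $k$-sparse vectors, such that every consistent $\beta$ is within $\rho$ of the list. By (4) and $\xi<\alpha$, we may start from the list $\{0\}$ with $\rho=(\|y\|_\infty+\sigma)/t$. While $\rho\ge L\sigma$, the following two steps halve $\rho$.

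**Branching.** From each list element, grow a tree of depth $J$. At a node $b$ of depth $i<J$, apply Lemma 7 for all $1\le j\le m$ and $0\le l\le L$, with the weight vector $\psi_l((y-Xb)/\rho)$ computed entrywise. For each resulting $u$, keep its $36L^2s_i$ largest entries in absolute value to get $u'$, and create the child $b+h\rho u'$. The tree has bounded size, and nodes of depth $i$ satisfy $k+\|b\|_0\le s_i$.

Let $\beta$ be consistent, and let $b$ be a node of depth $i<J$ with $\beta-b=r\rho v$, where $\|v\|=1$ and $r\in[a,1]$. For a uniformly random index $I$, put
$$U=\langle x_I,v\rangle,\qquad Y=(y_I-\langle x_I,b\rangle)/\rho .$$
Then $Y-rU=(y_I-\langle x_I,\beta\rangle)/\rho$, so Lemma 5 applies. By Lemma 7, some computed $u$ has $\langle u,v\rangle\ge1/(3L)$.

Since $\|u-u'\|_\infty\le1/(6L\sqrt{s_i})$ and $\|v\|_1\le\sqrt{s_i}$, we get $\langle u',v\rangle\ge1/(6L)$. The corresponding child satisfies
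$$\|\beta-b-h\rho u'\|^2\le\|\beta-b\|^2-\frac{2ah\rho^2}{6L}+h^2\rho^2=\|\beta-b\|^2-h^2\rho^2 .$$
Some root is within $\rho$ of $\beta$, so some node is within $a\rho$ of $\beta$.

Replace every node by its best $k$-sparse approximation, and call the results *candidates*. By the triangle inequality, some candidate $b_\beta$ is within $2a\rho\le\rho/4$ of $\beta$.

**Pruning.** Keep a candidate $b$ if the set $A_b=\{i:|y_i-\langle x_i,b\rangle|\le\theta\rho\}$ has at least $(\alpha-\xi)n$ elements. The new list is a maximal family of kept candidates with pairwise distances greater than $\rho/4$.

By (4) and Markov's inequality, $|\langle x_i,b_\beta-\beta\rangle|>\theta\rho/2$ for at most $64a^2n/\theta^2=\xi n$ indices. Also $\sigma\le\theta\rho/2$. So $b_\beta$ is kept, and $\beta$ is within $\rho/2$ of the new list.

If $b\ne b'$ are in the new list and $i\in A_b\cap A_{b'}$, then $|\langle x_i,b-b'\rangle|\le2\theta\rho\le t\|b-b'\|$. Hence $|A_b\cap A_{b'}|\le\xi n$ by (4). Bonferroni's inequality and (3) now show that the list has at most $\ell$ elements.

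After $O(\log(2+\|y\|_\infty/\sigma))$ rounds we have $\rho<L\sigma$, and we output the list. ∎

## 3. The lower bound

Call $(Z,Y)$ **dominated** if there is a finite measure $\nu$ with $\mathbb P(Y\in\cdot\mid Z=z)\le\nu$ for all $z$.

**Proposition 8.** *Every dominated $m$-hidden pair is hard below $K^{m+1}$.*

*Proof.* Let $v,v'$ be independent draws from the prior, and let $H$ be the size of the intersection of their supports. Then $\mathbb E\binom Hi\le(K^2/d)^i/i!\le1/i!$. So $\mathbb E2^H\le e$, and hence $\mathbb EH^r\le(2r)^r$ for integers $r\ge1$. Since $|\langle v,v'\rangle|\le2H/K$,
$$\mathbb E|\langle v,v'\rangle|^r\le(4r/K)^r.\tag{5}$$
Put $\lambda_j(y)=\mathbb E[h_j(Z)\mid Y=y]$ and $\kappa_j=\mathbb E\lambda_j(Y)^2$. Then $\kappa_j\le1$ for all $j$, and $\kappa_1=\dots=\kappa_m=0$.

*(LD).* Under $P_v$ we have $\mathbb E[H_j(x)\mid y]=\lambda_j(y)v^{\otimes j}$. On polynomials of degree at most $D$ in $X$, expectation under $P_v^n$ is therefore the $L^2(Q^n)$ inner product with
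$$R_v^{\le D}=\sum_{j_1+\dots+j_n\le D}\ \prod_i\lambda_{j_i}(y_i)\,h_{j_i}(\langle x_i,v\rangle).$$
At most $2^rn^{r/(m+1)}$ tuples $(j_i)$ have sum $r$ and all nonzero entries larger than $m$. By orthogonality and (5),
$$\big\|\mathbb E_vR_v^{\le D}-1\big\|^2=\sum_{r=1}^D\mathbb E\langle v,v'\rangle^r\sum_{j_1+\dots+j_n=r}\prod_i\kappa_{j_i}
\le\sum_{r=1}^D\Big(\frac{8Dn^{1/(m+1)}}K\Big)^r=o(1).$$
Cauchy–Schwarz gives (LD).

*(SQ).* The law of $(Z,Y)$ has a density $g\le1$ with respect to $\gamma\otimes\nu$. Let $\bar g(y)=\int g(z,y)\,d\gamma(z)$. The likelihood ratio $R_v=dP_v/dQ$ satisfies
$$\sum_j\kappa_j=\mathbb E_QR_v^2=\iint\frac{g^2}{\bar g}\,d\gamma\,d\nu\le\nu(\mathbb R)=:\Lambda .$$
It follows that $\langle R_v-1,R_{v'}-1\rangle=\sum_{j>m}\kappa_j\langle v,v'\rangle^j\le\Lambda|\langle v,v'\rangle|^{m+1}$.

Let $A$ be any set of prior mass at least $e^{-D}$. Jensen's inequality and (5) give, for large $K$,
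$$\big\|\mathbb E[R_v-1\mid v\in A]\big\|^2\le\Lambda\big(e^{2D}\,\mathbb E|\langle v,v'\rangle|^D\big)^{(m+1)/D}\le\Lambda\Big(\frac{4e^2D}K\Big)^{m+1}\le\frac1{2n}.$$

Consider a query with mean $q$ under $Q$ and mean $p_v$ under $P_v$. Its variance under $Q$ is at most $q(1-q)$. By the last display and Cauchy–Schwarz, each of the two sets
$$\big\{v:\pm(p_v-q)>\sqrt{q(1-q)/(2n)}\big\}$$
has mass less than $e^{-D}$. Outside them, $\Delta=|p_v-q|$ satisfies $2n\Delta^2\le p_v(1-p_v)+\Delta$. So either $\Delta\le1/n$ or $n\Delta^2\le p_v(1-p_v)$, and $q$ is a valid answer.

Let the oracle answer $q$ whenever this is valid. With probability $1-o(1)$, the output of the algorithm equals its output under the answers from $Q$, which is independent of $v$. Since $\mathbb E\,vv^\top=I/d$, Markov's inequality gives (SQ). ∎

**Proof of Theorem 2.** Take an $m$-hidden pair with $\mathbb P(Y=Z)>\alpha$. Replacing $Y$ by a function of $Y$ and independent randomness preserves $m$-hiddenness. First set $Y$ to $0$ when $|Y|>M$, with $M$ so large that $\mathbb P(Y=Z)>\alpha$ still holds. Then add the independent noise. The resulting pair is dominated, because the supremum of the noise density over shifts in $[-M,M]$ is integrable. Apply Proposition 8. ∎

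## 4. The thresholds: proof of Theorem 3

### The first threshold

Let $t=\sqrt{2\ln2}$, so that $\mathbb E|Z|1_{|Z|\le t}=\frac12\mathbb E|Z|$. For a $1$-hidden pair,
$$0=\mathbb E[Z\operatorname{sgn}Y]\ge2\,\mathbb E|Z|1_{Y=Z}-\mathbb E|Z|.$$
Hence $t\,\mathbb P(Y=Z)\le\frac12\mathbb E|Z|+\mathbb E(t-|Z|)_+=t\,\mathbb P(|Z|\le t)$.

For equality, let $Y=Z$ when $|Z|\le t$. Otherwise let $Y$ have the sign opposite to $Z$, with
$$e^{-Y^2/2}=1-e^{-Z^2/2}.$$
On each half-line, the substitution $u=e^{-z^2/2}$ turns $|z|\varphi(z)\,dz$ into $\varphi(0)\,du$. The map $u\mapsto1-u$ preserves this measure. So the two parts of $\mathbb E[Zg(Y)]$ cancel for every bounded $g$.

### The bound $\varepsilon_2>0.311$

For each $y$, let $p_y$ be whichever of the three polynomials $0$ and $z^2-1\pm z/2$ is largest at $y$. A $2$-hidden pair satisfies $\mathbb E\,p_Y(Z)=0$. Put
$$F_1(z)=(z^2-1+|z|/2)_+,\qquad F_2(z)=(1-z^2+|z|/2)_+ .$$
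Then $p_z(z)=F_1(z)$, and $p_y(z)\ge-F_2(z)$ for all $y$. Thus $\mathbb E[(F_1+F_2)(Z)1_{Y=Z}]\le\mathbb EF_2(Z)$. With $\kappa=17/16$, it follows that
$$\kappa\,\mathbb P(Y=Z)\le\mathbb EF_2(Z)+\mathbb E\big(\kappa-F_1(Z)-F_2(Z)\big)_+ .$$

Let $c=(\sqrt{17}-1)/4$. The last integrand equals $(|z|-1/4)^2$ for $|z|\le c$, equals $\kappa-|z|$ for $c\le|z|\le\kappa$, and vanishes elsewhere. Also $\mathbb EF_2(Z)=2c\varphi(1/c)+\varphi(0)$. Integration gives
$$\alpha_2\le2\Phi(\kappa)-1+\frac2\kappa\Big(c\varphi(1/c)-\frac{\varphi(c)}c+\varphi(\kappa)\Big).$$
To five decimals, $2\Phi(\kappa)-1=0.71199$, and the three terms in parentheses are $0.13716$, $-0.37671$ and $0.22687$. So $\alpha_2<0.689$.

### The bound $\varepsilon_2\le\mathbb P(|Z|>1)$

Let $\mu=(1-z^2)\varphi\,dz$ on $\{|z|<1\}$ and $\nu=(z^2-1)\varphi\,dz$ on $\{|z|>1\}$. Both measures have mass $2\varphi(1)$. The function $S(z)=z/(1-z^2)$ is injective on each of the two sets. We claim that $S_*\mu$ is below $S_*\nu$ in the convex order.

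By symmetry, it suffices to compare the integrals of $(S-a)_+$ for $a=c/(1-c^2)$ with $0<c<1$. Direct integration gives
$$\int(S-a)_+\,d\nu-\int(S-a)_+\,d\mu=2\varphi(1)-\frac{\varphi(c)-c^2\varphi(1/c)}{1-c^2}.$$
With $u=c^2$, we must therefore show that
$$g(u):=e^{-u/2}-ue^{-1/(2u)}\le2e^{-1/2}(1-u)\qquad(0<u<1).$$

The right side is the tangent to $g$ at $1$. The sign of $g''$ is the sign of $1/(2u)-u/2+3\ln u$. On $(0,1]$ this expression decreases from $+\infty$ and then increases to $0$. So $g$ is convex on some interval $(0,u_0]$ and concave on $[u_0,1]$. The inequality holds on $[u_0,1]$ by concavity. It holds on $(0,u_0]$ by convexity, because $g(0+)=1<2e^{-1/2}$. This proves the claim.

By Strassen's theorem [S], measures in convex order have a martingale coupling. So there is a coupling $\pi(dy,dz)$ of $\mu$ and $\nu$ under which $S(z)$ has conditional mean $S(y)$ given $y$. Let $Y=Z$ if $|Z|<1$, and otherwise draw $Y$ from $\pi(\cdot\mid z=Z)$. For bounded $f$,
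$$\mathbb E[(Z^2-1)f(Y)]=-\int f\,d\mu+\int f(y)\,d\pi=0,$$
$$\mathbb E[Zf(Y)]=\int Sf\,d\mu-\int S(z)f(y)\,d\pi=0 .$$
The pair is $2$-hidden, so $\alpha_2\ge\mathbb P(|Z|<1)$.

### The upper bound on $\alpha_m$

Let $r=\lfloor m/2\rfloor$ and $\mathcal K(y,z)=\sum_{j=0}^rh_j(y)h_j(z)$. As a function of $z$, the polynomial $\mathcal K(y,z)^2/\mathcal K(y,y)^2$ has degree at most $m$. It dominates $1_{z=y}$ and has Gaussian mean $1/\mathcal K(y,y)$. Hence $\alpha_m\le\sup_y1/\mathcal K(y,y)$.

Put $b_j=h_jh_j'=\sqrt j\,h_jh_{j-1}$, with $b_0=0$. The three-term recurrence gives $b_{j+1}(y)+b_j(y)=yh_j(y)^2$. Therefore
$$\tfrac12\tfrac d{dy}\mathcal K(y,y)=\sum_{j\le r}b_j(y)=y\,\big(h_{r-1}(y)^2+h_{r-3}(y)^2+\cdots\big),$$
and $\mathcal K(y,y)$ is smallest at $0$. With $q=\lfloor m/4\rfloor$,
$$\frac1{\alpha_m}\ge\mathcal K(0,0)=\sum_{i=0}^q\binom{2i}i4^{-i}=(2q+1)\binom{2q}q4^{-q}.$$
This gives $\alpha_{12}\le16/35<1/2$ and $\alpha_m\le(1+o(1))\sqrt{\pi/m}$.

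### The lower bound on $\alpha_m$

Fix $\eta\in(0,1)$. Let $\omega=\sqrt{2(1+\eta)m}$, $\Delta=2\pi/\omega$ and $I=[-\Delta/2,\Delta/2)$. We show that $Y=Z\bmod\Delta\in I$ is almost $m$-hidden, and then correct the error exactly.

Let $f_j$ be the Hermite functions, orthonormal in $L^2(\mathbb R)$. The span of $f_0,\dots,f_m$ is $\{p\varphi:\deg p\le m\}$. We use the classical facts $|f_j|\le1$ and $|\hat f_j|=\sqrt{2\pi}\,|f_j|$, together with Mehler's formula
$$\sum_jr^jf_j(x)^2=\frac1{\sqrt{\pi(1-r^2)}}\exp\Big(-\frac{1-r}{1+r}x^2\Big)\qquad(0<r<1).$$
Choose $r$ so close to $1$ that $\ln(1/r)<2(1+\eta)(1-r)/(1+r)$. Then $|f_j(l\omega)|\le Ce^{-cml^2}$ for $j\le m$ and nonzero integers $l$, where $c,C>0$ depend only on $\eta$. Define
$$e_j(y)=\Delta\sum_{l\in\mathbb Z}f_j(y+l\Delta)-\int f_j .$$
Poisson summation gives $|e_j(y)|\le C'e^{-cm}$ for $j\le m$. So for large $m$ the function
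$$w(z,y)=-\frac{2(1-\eta)}\eta\sum_{j\le m}e_j(y)f_j(z)$$
satisfies $|w|\le1$.

Define the law of $(Z,Y)$ as the sum of three measures:

1. $(1-\eta)$ times the law of $(Z,Z\bmod\Delta)$;
2. the measure with density $\frac\eta{2\Delta}\varphi(z)(1+w(z,y))$ on $\mathbb R\times I$, whose $z$-marginal is at most $\eta\gamma$;
3. the remaining part of $\gamma$, with $Y$ equal to a fixed point outside $I$.

Let $p$ have degree at most $m$ and Gaussian mean zero, and write $p\varphi=\sum_jc_jf_j$. Consider the signed measure $\mathbb E[p(Z);Y\in dy]$. On $I$, the first part contributes the density $(1-\eta)\Delta^{-1}\sum_jc_je_j(y)$, and the second contributes its negative. The remaining atom also vanishes, since $\mathbb E\,p(Z)=0$. The pair is therefore $m$-hidden, and
$$\alpha_m\ge(1-\eta)\,\mathbb P(Z\in I)\sim(1-\eta)\sqrt{\frac\pi{(1+\eta)m}} .$$
Letting $\eta\to0$ completes the proof of Theorem 3. ∎

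## 5. The maximum bias: proof of Theorem 4

Let $Z,G$ be independent standard Gaussians. For $b>0$, put $Y_0=bZ+G$. Consider a game between a score function $\psi:\mathbb R\to[-1,1]$ and a corruption probability $a=a(Z,G)\in[0,1]$ with $\mathbb Ea\le\varepsilon$. Its value is
$$V(b)=\max_\psi\min_a\ \mathbb E\big[(1-a)Z\psi(Y_0)-a|Z|\big].$$
Both strategy sets are convex and weakly compact in $L^2$. The payoff is affine and weakly continuous in each strategy. So the extrema are attained, and Sion's minimax theorem allows us to exchange them.

For integrable $W\ge0$ we have $\max_a\mathbb E[aW]=\min_{\lambda\ge0}\{\lambda\varepsilon+\mathbb E(W-\lambda)_+\}$. Taking $W=Z\psi(Y_0)+|Z|$ gives
$$V(b)=\max_{\psi,\ \lambda\ge0}J_b(\psi,\lambda),\qquad J_b(\psi,\lambda)=\mathbb E\min\{Z\psi(bZ+G),\ \lambda-|Z|\}-\lambda\varepsilon.\tag{6}$$
Define
$$B(\varepsilon)=\inf\{b>0:V(b)\ge0\}.\tag{7}$$

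### Part 3, and finiteness of $B$

Choose $t$ with $\mathbb P(|Z|>t)=\varepsilon$. Let $T=\mathbb E|Z|1_{|Z|>t}=\max_a\mathbb E[a|Z|]$. We claim that
$$\sqrt{\frac2\pi}\,\frac b{\sqrt{1+b^2}}-2T\le V(b)\le b-T .$$
For the lower bound, take $\psi=\operatorname{sgn}$. For the upper bound, take $a=1_{|Z|>t}$ and use $|\mathbb E\psi(x+G)-\mathbb E\psi(G)|\le|x|$.

Since $\varepsilon<\varepsilon_1$, we have $2T<\sqrt{2/\pi}$. Thus $0<B<\infty$. As $\varepsilon\to0$, the two bounds give $B\asymp T\sim\varepsilon\sqrt{2\ln(1/\varepsilon)}$.

### An optimal score is monotone

Suppose $V(b)\ge0$, and let $(\psi,\lambda)$ be optimal in (6). Then $\lambda>0$, since $J_b(\psi,0)=-\mathbb E|Z|$. For this $\lambda$, we may replace $\psi(y)$ by any measurable choice of maximizer of the concave function
$$s\mapsto\mathbb E\big[\min\{Zs,\lambda-|Z|\}\mid Y_0=y\big],\qquad s\in[-1,1].$$
For $s\in(-1,1)$, its derivative has the sign of
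$$\int z\,1_{\{zs+|z|<\lambda\}}\;e^{byz-(1+b^2)z^2/2}\,dz .$$
This integral is nondecreasing in $y$. So the smallest maximizer is nondecreasing in $y$, and we take it as $\psi$. It is not constant, because a constant score has payoff $-T<0$ against $a=1_{|Z|>t}$.

For $b'>b$, monotonicity gives $Z\psi(b'Z+G)\ge Z\psi(bZ+G)$ pointwise. On $\{|Z|<\lambda/2\}$ the minimum in (6) equals its first argument, and $x\mapsto\mathbb E\psi(x+G)$ is strictly increasing. Hence $J_{b'}(\psi,\lambda)>J_b(\psi,\lambda)\ge0$.

It follows that for every $b>B$ there are a nondecreasing $\psi$ and a $\lambda>0$ with $J_b(\psi,\lambda)>0$.

### Part 1

Fix such $b,\psi,\lambda$, and let $\Psi$ be a primitive of $\psi$. It is convex and $1$-Lipschitz. For $\theta\in(0,1)$, put
$$f_g(z)=\min\Big\{\frac{\Psi(g+z)-\Psi(g+(1-\theta)z)}\theta,\ \lambda b-|z|\Big\}.$$
By dominated convergence, $\mathbb Ef_G(bZ)-\lambda b\varepsilon\to bJ_b(\psi,\lambda)$ as $\theta\to0$. Fix $\theta$ so that this difference is positive, and call it $4\delta$. Take the penalty level $\mu=\delta/(b\sqrt k)$, and define
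$$\mathcal U=\{u:\|u\|_2\le b,\ \mu\|u\|_1\le b+4\delta\}.$$

Let $g_i$ be the noise variables. Each $f_g$ vanishes at $0$ and is $2/\theta$-Lipschitz. By symmetrization and contraction, the averages
$$\frac1n\sum_if_{g_i}(\langle x_i,u\rangle)\qquad\text{and}\qquad\frac1n\sum_i|\langle x_i,u\rangle|$$
differ from their means by $O_{\mathbb P}(\sqrt{k\log d/n})$, uniformly on $\mathcal U$. Work on the event that both deviations are at most $\delta$.

Let $F(u)$ be the penalized objective at $\beta-u$. For $u\in\mathcal U$, we bound $\theta^{-1}[F(u)-F((1-\theta)u)]$ from below.

* Since $\beta$ is $k$-sparse, the penalty contributes at least $\mu(\|u\|_1-2\sqrt k\|u\|_2)\ge\mu\|u\|_1-2\delta$.
* Write $z_i=\langle x_i,u\rangle$. The loss of a clean observation contributes at least $f_{g_i}(z_i)/n$.
* The loss of any observation contributes at least $-|z_i|/n\ge(f_{g_i}(z_i)-\lambda b)/n$.

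If $\|u\|_2=b$, the total is at least $4\delta-\delta-2\delta>0$. If $\mu\|u\|_1=b+4\delta$, it is at least $-(b+\delta)+(b+2\delta)>0$.

So $F(u)>F((1-\theta)u)$ at every boundary point of $\mathcal U$. By convexity, $F$ strictly increases along each ray from the origin after the ray leaves $\mathcal U$. Hence minimizers exist, and all of them lie in $\mathcal U$.

### Part 2

Let $0<b<B$, so that $V(b)<0$. For a corruption probability $a$, define the signed measure $\zeta(A)=\mathbb E[(1-a)Z1_{Y_0\in A}]$, with Jordan decomposition $\zeta^+-\zeta^-$. By the minimax theorem, some $a$ satisfies
$$\zeta^+(\mathbb R)+\zeta^-(\mathbb R)<\mathbb E[a|Z|].$$
After multiplying $a$ by a constant slightly below $1$, we may also assume $\mathbb Ea<\varepsilon$. Since $\zeta(\mathbb R)=-\mathbb E[aZ]$,
$$s:=\mathbb E[aZ_-]-\zeta^+(\mathbb R)=\mathbb E[aZ_+]-\zeta^-(\mathbb R)>0 .$$

Define $Y$ as follows. With probability $1-a(Z,G)$, let $Y=Y_0$. Otherwise draw $Y$ from the probability measure proportional to $\zeta^++s\delta_0$ if $Z<0$, and to $\zeta^-+s\delta_0$ if $Z>0$. Here $\delta_0$ is the point mass at $0$. For every Borel set $A$,
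$$\mathbb E[Z1_{Y\in A}]=\zeta(A)-(\zeta^++s\delta_0)(A)+(\zeta^-+s\delta_0)(A)=0 .$$
So $(Z,Y)$ is $1$-hidden.

Finally, set $Y$ to $0$ when $|Y|>M$, with $M$ so large that $\mathbb P(Y\ne Y_0)<\varepsilon$. The pair remains $1$-hidden. It is dominated by the sum of Lebesgue measure on $[-M,M]$, the two replacement laws, and $\delta_0$. Proposition 8 shows that it is hard below $K^2$.

An estimate with $|\langle\hat\beta,v\rangle|\le d^{-1/4}\|\hat\beta\|$ satisfies $\|\hat\beta-bv\|^2\ge b^2(1-d^{-1/2})$, which gives the stated error bound. ∎
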